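\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{lemmaA}{Lemma A.1}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}_\alpha}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{A short proof of the existence of stationary Navier-Stokes flows around a rotating obstacle in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We give a short proof of the theorem of Higaki, Maekawa, and Nakahara on the existence, uniqueness, and far-field behavior of planar stationary flows around a rotating obstacle. The proof shows in addition that only the uniqueness requires small data.

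\vspace{0.3cm}

\noindent{\bf Keywords}\, Navier-Stokes equations $\cdot$ planar exterior domains $\cdot$ rotating obstacle $\cdot$ energy method

\vspace{0.3cm}

\noindent{\bf Mathematics Subject Classification (2020)}\, 35Q30 $\cdot$ 35B40 $\cdot$ 76D05

\section{Introduction}\label{sec.intro}

This paper concerns a viscous incompressible fluid in the plane, surrounding an obstacle that turns with a constant angular velocity $\alpha\ne0$. Let $\Omega\subset\R^2$ be an exterior domain with smooth compact boundary, and let $O(\tau)$ be the rotation by the angle $\tau$, so that the fluid fills $O(\alpha t)\Omega$ at time $t$. A flow that is stationary in the frame of the obstacle $\Omega^c=\R^2\setminus\Omega$ satisfies
\begin{equation}\tag{NS$_\alpha$}\label{NS}
\left\{\begin{aligned}
-\Delta u-\alpha(x^\bot\cdot\nabla u-u^\bot)+\nabla p&=-u\cdot\nabla u+f,\quad \dv u=0, && x\in\Omega,\\
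u&=\alpha x^\bot, && x\in\partial\Omega,\\
u&\to0, && |x|\to\infty,
\end{aligned}\right.
\end{equation}
where $x^\bot=(-x_2,x_1)^\top$. By a \emph{solution} we mean a pair $(u,\nabla p)\in W^{2,2}_{loc}(\overline\Omega)^2\times L^2_{loc}(\overline\Omega)^2$ satisfying \eqref{NS}.

For $s\ge0$, let $L^\infty_s$ be the space with norm $\|h\|_{L^\infty_s}=\|(1+|x|)^sh\|_{L^\infty}$, and let $L^\infty_{s,0}$ be the subspace where $\esssup_{|x|\ge R}|x|^s|h(x)|\to0$ as $R\to\infty$. We write $(\dv F)_i=\sum_j\partial_jF_{ij}$. The stress tensor is $T(u,p)=\nabla u+(\nabla u)^\top-p\,\mathbb I$, and $\nu$ is the unit normal on $\partial\Omega$ pointing out of $\Omega$.

Our main theorem is the following.

\begin{theorem}\label{thm.main}
Let $\alpha\ne0$, and let $f=\dv F\in L^2(\Omega)^2$ with $F\in L^\infty_2(\Omega)^{2\times2}$ and $F_{12}-F_{21}\in L^1(\Omega)$.

\noindent{\rm(i)} Problem \eqref{NS} has a solution with $\nabla u\in L^2(\Omega)^{2\times2}$.

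\noindent{\rm(ii)} Every solution satisfies $u\in L^\infty_1(\Omega)^2$. If $F\in L^\infty_{2,0}(\Omega)^{2\times2}$, then
\begin{equation}\label{asymp}
u(x)=\beta\frac{x^\bot}{4\pi|x|^2}+o(|x|^{-1}),\qquad|x|\to\infty,
\end{equation}
where
\begin{equation}\label{beta}
\beta=\int_{\partial\Omega}y^\bot\cdot\big(T(u,p)\nu\big)\dd\sigma_y+\lim_{\delta\downarrow0}\int_\Omega e^{-\delta|y|^2}y^\bot\cdot f\dd y .
\end{equation}

\noindent{\rm(iii)} There is $\epsilon_0=\epsilon_0(\Omega)>0$ such that, if
\begin{equation}\label{small}
|\alpha|^{\frac12}+|\alpha|^{-\frac12}\|F\|_{L^2(\Omega)}<\epsilon_0,
\end{equation}
then there is only one solution with $\nabla u\in L^2(\Omega)^{2\times2}$.
\end{theorem}

\begin{remark}\label{rem.main}
(i) Theorem \ref{thm.main} contains the main theorem of Higaki, Maekawa, and Nakahara \cite[Theorem 1.1]{HMN}. They obtain a solution in $L^\infty_1$, the expansion \eqref{asymp}, and uniqueness in a class of small solutions with $\nabla u\in L^2$, under the condition
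\begin{equation}\label{small.HMN}
|\alpha|^{\frac12}\big|\log|\alpha|\big|+|\alpha|^{-\frac12}\big|\log|\alpha|\big|\big(\|f\|_{L^2(\Omega)}+\|F\|_{L^\infty_2(\Omega)}+\|F_{12}-F_{21}\|_{L^1(\Omega)}\big)<\epsilon .
\end{equation}
Here $|\alpha|<e^{-1}$ is understood, as in their proof. Since $\|F\|_{L^2}\le2\|F\|_{L^\infty_2}$, this condition with $\epsilon\le\epsilon_0/2$ implies \eqref{small}. In the Appendix we check that the solution also obeys the bounds which describe their class.

\noindent(ii) If $F\in L^\infty_{2+\gamma}(\Omega)^{2\times2}$ with $0<\gamma\le1$, the remainder in \eqref{asymp} is $O(|x|^{-1-\gamma})$. This is immediate from \eqref{osc.decay} and \eqref{mean.decay} below.
\end{remark}

We now describe earlier work. Leray \cite{L} constructed exterior flows with finite Dirichlet integral as limits of flows in bounded domains. In the plane the Dirichlet integral does not control the velocity at infinity, and the condition there may be lost in the limit; see \cite[Chapter XII]{G}. Hishida \cite{H} discovered that the rotation of the obstacle removes the Stokes paradox, and found the profile $x^\bot/|x|^2$ for the linear problem. The proof in \cite{HMN} refines his expansion of the fundamental solution by means of oscillatory integrals. It then transfers the result to $\Omega$ through a regularized problem, and runs a contraction argument with several norms and a logarithmic Hardy inequality.

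Two later papers are closest to ours. Hishida and Kyed \cite{HK} shortened the linear theory in $\R^2$. They pass to the inertial frame, as Galdi \cite{G1} did in three dimensions, and split the resulting periodic flow into its mean and its oscillating part. The latter is estimated by the time-periodic fundamental solution of Kyed \cite{K}, using multiplier theorems and Bessel functions. They deduce the asymptotics of a given small solution for forces of order $|x|^{-3-\delta}$; existence is not their subject. Gallagher, Higaki, and Maekawa \cite{GHM} treat every $\alpha\ne0$ when the obstacle is a disk and the force is small relative to $\alpha$. They estimate the nonradial part of the flow in $L^2$ by an energy identity for each angular Fourier mode, estimate the radial part in $L^\infty$, and use that the interaction of two radial parts is a gradient. We borrow the splitting from these two papers, and the three points just listed from \cite{GHM}.

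The idea of our proof is as follows. Write $u=\bar u+\tilde u$, where $\bar u$ is the mean of $u$ over all rotations. The Dirichlet integral alone bounds $\bar u$ and forces it to vanish at infinity. For $\tilde u$ we test the equation with its angular antiderivative, cut off near the obstacle. This replaces the mode-by-mode identity of \cite{GHM}, works for any shape of the obstacle, and is akin to the familiar estimate of time translates of nonstationary weak solutions. The rotation term produces $|\alpha|\|\tilde u\|_{L^2}^2$, whereas the nonlinear term is only \emph{linear} in $\|\tilde u\|_{L^2}$. Leray's approximations are therefore bounded in a norm that retains the condition at infinity, for data of any size, and the same estimate gives uniqueness for small data. Next, Duhamel's formula and one integration by parts in time give $\tilde u=O(|x|^{-2})$. Finally, the balance of angular momentum is a first order ordinary differential equation for $\bar u$, and integrating it gives \eqref{asymp}. No result of \cite{GHM,HMN,H,HK} is used.

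Section \ref{sec.pre} introduces the splitting and lists the classical facts we need. Section \ref{sec.linear} contains the two linear estimates, and Section \ref{sec.nonlinear} the proof of Theorem \ref{thm.main}.

\section{Preliminaries}\label{sec.pre}

Let $B_R=\{|x|<R\}$, $\Omega_R=\Omega\cap B_R$, and $\Omega_\infty=\Omega$. Fix $R_0\ge1$ with $\Omega^c\subset B_{R_0}$, and a radial function $\varphi\in C_0^\infty(B_{2R_0})$ with $0\le\varphi\le1$ and $\varphi=1$ near $\overline{B_{R_0}}$. We extend $F$ by zero, and any solution $u$ by $\alpha x^\bot$, to the obstacle. Integrals and norms $\|\cdot\|_q=\|\cdot\|_{L^q}$ without a stated domain are taken over $\R^2$. The letter $C$ denotes constants that depend only on $\Omega$ and $\max\{1,|\alpha|\}$.

We use polar coordinates $(r,\theta)$ with unit vectors $e_r,e_\theta$, and the notation $\nabla^\bot=(-\partial_2,\partial_1)^\top$, $\rot u=\partial_1u_2-\partial_2u_1$, $(\nabla u)_{ij}=\partial_ju_i$, $(u\otimes w)_{ij}=u_iw_j$. Rotations act on scalars, vectors, and matrices by
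\[
\cR_\tau\psi=\psi(O(\tau)x),\qquad\cR_\tau u=O(\tau)^\top u(O(\tau)x),\qquad\cR_\tau G=O(\tau)^\top G(O(\tau)x)O(\tau).
\]
The generator $\cD$ of this group is $\cD\psi=\partial_\theta\psi$ on scalars and $\cD u=x^\bot\cdot\nabla u-u^\bot$ on vectors. Thus the linear operator in \eqref{NS} is $\cL=-\Delta-\alpha\cD$. Set
\[
\bar h=\frac1{2\pi}\int_0^{2\pi}\cR_\tau h\dd\tau,\qquad\tilde h=h-\bar h,\qquad\cJ h=\frac1{2\pi}\int_0^{2\pi}(\tau-\pi)\cR_\tau h\dd\tau .
\]
These operations commute with $\nabla$, $\nabla^\bot$, $\dv$, $\rot$, $\cD$, and with multiplication by radial functions. They are bounded on the Lebesgue and Sobolev spaces over disks and annuli centered at the origin, and they preserve radial majorants up to a constant. The first two are orthogonal projections in $L^2$. We have $\cD\bar h=\cJ\bar h=0$, and an integration by parts in $\tau$ gives
\begin{equation}\label{DJ}
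\cD\cJ h=\cJ\cD h=\tilde h .
\end{equation}

A solenoidal field $u\in W^{1,2}_{loc}(\R^2)^2$ has a stream function, $u=\nabla^\bot\psi$. Hence its mean $\bar u=\nabla^\bot\bar\psi$ is a circular flow $a(r)e_\theta$. For two such fields, with $\bar w=c(r)e_\theta$, the field $\dv(\bar u\otimes\bar w)=-r^{-1}ac\,e_r$ is a gradient. Against solenoidal test fields we may therefore replace $u\otimes w$ by
\[
N(u,w)=u\otimes w-\bar u\otimes\bar w=\tilde u\otimes\tilde w+\bar u\otimes\tilde w+\tilde u\otimes\bar w .
\]
Let $X$ be the space of solenoidal fields $u\in W^{1,2}_{loc}(\R^2)^2$ with
\[
\|u\|_X=\|\nabla u\|_2+|\alpha|^{\frac12}\|\tilde u\|_2<\infty .
\]

\begin{lemma}\label{lem.product}
Let $u,w\in X$. Then $\bar u(x)\to0$ as $|x|\to\infty$, and
\begin{align}
\|\bar u\|_\infty+\big\||x|^{-1}\bar u\big\|_2&\le C\|\nabla u\|_2,\label{mean}\\
\|N(u,w)\|_2&\le C\big(\|\tilde u\|_2\|\nabla w\|_2+\|\nabla u\|_2\|\tilde w\|_2\big),\label{N2}\\
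\|N(u,u)\|_4&\le C\|\tilde u\|_2^{1/2}\|\nabla u\|_2^{3/2}.\label{N4}
\end{align}
\end{lemma}

\begin{proof}
For $\bar u=a(r)e_\theta$ we have $|\nabla\bar u|^2=a'^2+a^2/r^2$, so that
\[
\int_0^\infty|(a^2)'|\dd r\le\int_0^\infty\Big(a'^2+\frac{a^2}{r^2}\Big)r\dd r\le\frac1{2\pi}\|\nabla u\|_2^2 .
\]
Thus $a^2$ has a limit at infinity, which is zero because $a^2/r$ is integrable. This proves \eqref{mean}. The other two bounds follow from \eqref{mean}, H\"older's inequality, and the Gagliardo-Nirenberg inequality $\|h\|_q\le C\|h\|_2^{2/q}\|\nabla h\|_2^{1-2/q}$ for $q=4,8$.
\end{proof}

\begin{lemma}\label{lem.cutoff}
For $w=\nabla^\bot\psi\in X$ and $\chi_n(x)=\varphi(x/n)$, set
\[
w_n=\chi_n\bar w+\nabla^\bot(\chi_n\tilde\psi)=\chi_nw+\tilde\psi\,\nabla^\bot\chi_n .
\]
Then $w_n\in X$ has compact support, $\|w_n-w\|_X\to0$, and $\int w\cdot\cD w_n\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
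We have $|\partial_\theta\psi|\le|x||\tilde w|$, so Wirtinger's inequality on circles gives $|x|^{-1}\tilde\psi\in L^2$. Also $|x|^{-1}\bar w\in L^2$ by \eqref{mean}. Since $w_n=w$ in $B_n$ and $|\nabla^j\chi_n|\le C|x|^{-j}$ for $j=1,2$, dominated convergence gives $\|w_n-w\|_X\to0$.

Next, $\cD w_n=\chi_n\cD w+\partial_\theta\psi\,\nabla^\bot\chi_n$. Both $w\cdot\cD w=\frac12\partial_\theta|w|^2$ and $\partial_\theta\psi\,(\bar w\cdot\nabla^\bot\chi_n)$ have mean zero on circles. Hence
\[
\Big|\int w\cdot\cD w_n\Big|=\Big|\int\partial_\theta\psi\,(\tilde w\cdot\nabla^\bot\chi_n)\Big|\le C\int_{|x|\ge n}|\tilde w|^2\to0.\qedhere
\]
\end{proof}

We close this section with two classical facts. The first is Hopf's extension of the boundary data \cite{Ho}. There is a solenoidal $b\in C_0^\infty(B_{2R_0})^2$, equal to $\alpha x^\bot$ on $\Omega^c$, such that
\begin{equation}\label{hopf}
\|b\|_{W^{1,\infty}}\le C|\alpha|,\qquad\big\||b|\,v\big\|_2\le\tfrac12\min\{1,|\alpha|\}\,\|\nabla v\|_2
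\end{equation}
for all $v\in W^{1,2}_{loc}(\R^2)^2$ vanishing on $\Omega^c$. Indeed, let $d(x)={\rm dist}(x,\Omega^c)$ and $b=\frac\alpha2\nabla^\bot(\zeta(d)|x|^2)$. Here $\zeta$ is smooth, $0\le\zeta\le1$, $\zeta=1$ near $0$, $\zeta=0$ on $[\delta,\infty)$, and $|\zeta'(s)|\le\delta/s$. Then $|b|\le c(\Omega)|\alpha|\delta/d$, and Hardy's inequality near $\partial\Omega$ gives \eqref{hopf} for a small $\delta$ depending only on $\Omega$ and $\max\{1,|\alpha|\}$.

The second is the local regularity of the Stokes system \cite[Chapter IV]{G}. Let $1<q\le2$ and $R_0<R<R'<\infty$. Suppose that $u\in W^{1,2}(\Omega_{R'})^2$ is solenoidal, equals $\alpha x^\bot$ on $\partial\Omega$, and satisfies $-\Delta u=h\in L^q(\Omega_{R'})^2$ against solenoidal fields in $C_0^\infty(\Omega_{R'})^2$. Then $-\Delta u+\nabla p=h$ for some $p$, and
\begin{equation}\label{stokes}
\|u\|_{W^{2,q}(\Omega_R)}+\|\nabla p\|_{L^q(\Omega_R)}\le c(\Omega,q,R,R')\big(\|h\|_{L^q(\Omega_{R'})}+\|u\|_{W^{1,2}(\Omega_{R'})}+|\alpha|\big).
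\end{equation}

\section{Stokes system with rotation}\label{sec.linear}

\subsection{Energy estimate in the exterior domain}

For $2R_0<R\le\infty$, let $X_R$ consist of the fields in $X$ that vanish a.e.\ outside $\Omega_R$. We call $w\in X_R$ a \emph{weak solution} of $\cL w+\nabla p=\dv G$ in $\Omega_R$ if
\begin{equation}\label{weak}
\int\nabla w:\nabla\phi+\alpha\int w\cdot\cD\phi=-\int G:\nabla\phi\qquad\text{for all compactly supported }\phi\in X_R .
\end{equation}

\begin{lemma}\label{lem.energy}
Let $G\in L^2(\R^2)^{2\times2}$ and let $w\in X_R$ satisfy \eqref{weak}. Then, with $C$ independent of $R$,
\begin{equation}\label{energy}
\|\nabla w\|_2^2=-\int G:\nabla w,\qquad\|w\|_X^2\le C\|G\|_2\|\nabla w\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $w=\nabla^\bot\psi$ with $\int_{B_{2R_0}}\psi=0$. If $R<\infty$, then $\psi$ is constant outside $B_R$, so $\tilde\psi=\cJ\psi=0$ there. Hence all the test fields below belong to $X_R$. Testing with the field $w_n$ of Lemma \ref{lem.cutoff} and letting $n\to\infty$ gives the identity in \eqref{energy}. In particular $\|\nabla w\|_2\le\|G\|_2$.

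Since $w=0$ on $\Omega^c$, Poincar\'e's inequality gives $\|\psi\|_{W^{2,2}(B_{2R_0})}\le C\|\nabla w\|_2$. Therefore the field
\[
\phi=\nabla^\bot\big((1-\varphi)\cJ\psi\big)=\cJ\tilde w-\nabla^\bot(\varphi\,\cJ\psi)
\]
lies in $X_R$ and satisfies $\|\nabla\phi\|_2\le C\|\nabla w\|_2$. Its truncation in the sense of Lemma \ref{lem.cutoff} is $\phi_n=\nabla^\bot(\chi_n(1-\varphi)\cJ\psi)$. By \eqref{DJ} we have $\cD\phi_n=\tilde w_n-\nabla^\bot(\varphi\tilde\psi)$ for $n\ge2$, and $\int w\cdot\tilde w_n=\int\tilde w\cdot\tilde w_n\to\|\tilde w\|_2^2$. Testing with $\phi_n$ and letting $n\to\infty$, we find
\[
\alpha\|\tilde w\|_2^2=\alpha\int w\cdot\nabla^\bot(\varphi\tilde\psi)-\int(\nabla w+G):\nabla\phi .
\]
The right-hand side is at most $C(\|\nabla w\|_2+\|G\|_2)\|\nabla w\|_2\le C\|G\|_2\|\nabla w\|_2$ in absolute value.
\end{proof}

\subsection{Pointwise estimate in the far field}

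Let $\Gamma(x,t)=(4\pi t)^{-1}e^{-|x|^2/4t}$. The classical Oseen tensor is
\[
K(x,t)=-\int_t^\infty(\nabla^\bot\otimes\nabla^\bot)\Gamma(x,s)\dd s .
\]
From this formula we see that $K(t)*h$ is solenoidal, that $\rot(K(t)*h)=e^{t\Delta}\rot h$, and that
\begin{equation}\label{oseen}
|\nabla^mK(x,t)|\le C\int_t^\infty(|x|^2+s)^{-2-\frac m2}\dd s\le C(|x|^2+t)^{-1-\frac m2},\qquad0\le m\le3 .
\end{equation}
We set
\[
t_0=|\alpha|^{-1},\qquad k(x)=\min\{|x|^{-1},\,t_0|x|^{-3}\},\qquad Z=L^4(\R^2)+L^\infty_{0,0}(\R^2).
\]
Note that $k\in L^1(\R^2)$.

\begin{lemma}\label{lem.pointwise}
Let $u\in W^{1,2}_{loc}(\R^2)^2\cap W^{2,2}_{loc}(\overline\Omega)^2$ be solenoidal and let $p\in W^{1,2}_{loc}(\overline\Omega)$. Suppose that $\tilde u$ and $G$ have components in $Z$, and that
\begin{equation}\label{osc.eq}
\cL\tilde u+\nabla\tilde p=\dv\tilde G,\qquad|x|>R_0 .
\end{equation}
Then $\tilde u(x)\to0$ as $|x|\to\infty$. Moreover, if $G=G_1+G_2$, where $|G_1|\le\rho$ with $\rho$ bounded and radial, and $G_2\in L^4$, then
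\begin{equation}\label{pointwise}
|\tilde u(x)|\le C\Big(\Lambda\log\Big(1+\frac{t_0}{|x|^2}\Big)+(k*\rho)(x)+t_0^{1/4}\|G_2\|_4\Big),\qquad|x|\ge4R_0 .
\end{equation}
Here $\Lambda=\|u\|_{W^{2,2}(\Omega_{2R_0})}+\|\nabla p\|_{L^2(\Omega_{2R_0})}+\|G\|_{L^2(\Omega_{2R_0})}$.
\end{lemma}

\begin{proof}
Write $u=\nabla^\bot\psi$ and put $z=\nabla^\bot((1-\varphi)\tilde\psi)$. Then $\bar z=0$, and $z=\tilde u$ for $|x|\ge2R_0$. In $\R^2$ we have
\[
\cL z+\nabla\big((1-\varphi)\tilde p\big)=h,\qquad h=\dv\big((1-\varphi)\tilde G\big)+g,
\]
where $g=\cL z-(1-\varphi)\cL\tilde u+(\tilde G-\tilde p\,\mathbb I)\nabla\varphi$. The field $g$ is supported in $\{R_0\le|x|\le2R_0\}$, and $\|g\|_2\le C\Lambda$ by Wirtinger's inequality for $\tilde\psi$ and $\tilde p$.

Let $\omega=\rot z$, $S(t)=\cR_{\alpha t}e^{t\Delta}$, and $Y(t)=\cR_{\alpha t}(K(t)*h)$, where the divergence in $h$ is put on the kernel. In the sense of tempered distributions $(\Delta+\alpha\cD)\omega=-\rot h$, and hence
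\[
\partial_tS(t)\omega=(\Delta+\alpha\cD)S(t)\omega=-\rot Y(t).
\]
Also $\Delta S(t)\omega\to0$ uniformly as $t\to\infty$, because $z\in Z$. It follows that
\begin{align*}
\omega&=S(t_0)\omega+\int_0^{t_0}\rot Y\dd t,\\
-\alpha\cD S(t_0)\omega&=\rot Y(t_0)+\Delta S(t_0)\omega=\rot Y(t_0)+\int_{t_0}^\infty\rot\Delta Y\dd t .
\end{align*}
Since $\bar\omega=0$, we have $S(t_0)\omega=\cJ\cD S(t_0)\omega$ by \eqref{DJ}. Thus $\omega=\rot z^*$, with the solenoidal field
\begin{equation}\label{formula}
z^*=\int_0^{t_0}Y\dd t-\frac1\alpha\,\cJ\Big(Y(t_0)+\int_{t_0}^\infty\Delta Y\dd t\Big),
\end{equation}
provided these integrals converge.

By \eqref{oseen} and H\"older's inequality, for $j=0,1$ and $|x|\ge4R_0$,
\[
|\Delta^jY(x,t)|\le C\Big(\Lambda(|x|^2+t)^{-1-j}+\big((|\cdot|^2+t)^{-\frac32-j}*\rho\big)(x)+t^{-\frac34-j}\|G_2\|_4\Big).
\]
The same bound holds for all $x$ if the first term is replaced by $\Lambda t^{-\frac12-j}$. The second term is at most $Ct^{-\frac12-j}\|\rho\|_\infty$. So the integrals in \eqref{formula} converge uniformly in $x$, and $z^*$ is bounded.

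The bound above is radial in $x$, so it survives the application of $\cJ$. Integrating it in $t$ yields the three terms of \eqref{pointwise}, with $z^*$ in place of $\tilde u$. For the second term, for instance,
\[
\int_0^{t_0}\frac{\dd t}{(|x|^2+t)^{3/2}}+\frac{t_0}{(|x|^2+t_0)^{3/2}}+t_0\int_{t_0}^\infty\frac{\dd t}{(|x|^2+t)^{5/2}}\le Ck(x).
\]
Any $G\in Z$ can be split so that $\|G_2\|_4$ is as small as we please and $\rho$ tends to zero at infinity. Then $k*\rho$ tends to zero as well, and so $z^*(x)\to0$ as $|x|\to\infty$.

Finally, $z-z^*$ is solenoidal and irrotational, hence harmonic. Its components belong to $Z$, so it vanishes by the mean value property.
\end{proof}

\section{Solvability of the nonlinear problem}\label{sec.nonlinear}

We look for $u$ in the form $u=b+v$, with $b$ as in \eqref{hopf}. Since $\cD b=\dv(b\otimes x^\bot-x^\bot\otimes b)$, the equation for $v$ is
\begin{equation}\label{eq.v}
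\cL v+\nabla p=\dv(F_b-u\otimes u),\qquad F_b=F+\nabla b+\alpha(b\otimes x^\bot-x^\bot\otimes b).
\end{equation}
We abbreviate
\[
E=|\alpha|+\|F\|_2,\qquad\kappa=|\alpha|^{-\frac12}E ,
\]
so that \eqref{small} reads $\kappa<\epsilon_0$.

For any $v\in X_R\cap L^4$ we have $\int u\cdot\nabla|v|^2=0$. To see this, insert $\chi_n$ and note that $u,v\in L^4$ and $\|\nabla\chi_n\|_4\to0$. Hence $\int(u\otimes u):\nabla v=\int(b\otimes u):\nabla v$, and \eqref{hopf} gives
\begin{equation}\label{coercive}
\Big|\int(F_b-u\otimes u):\nabla v\Big|\le\Big(\|F\|_2+C|\alpha|+\tfrac12\min\{1,|\alpha|\}\|\nabla v\|_2\Big)\|\nabla v\|_2 .
\end{equation}

\begin{lemma}\label{lem.apriori}
Let $2R_0<R\le\infty$, and let $v\in X_R\cap L^4$ be a weak solution of \eqref{eq.v} in $\Omega_R$. Then, with $C$ independent of $R$,
\begin{equation}\label{apriori}
\|\nabla u\|_2\le CE,\qquad\|u\|_X\le C(1+\kappa)E .
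\end{equation}
\end{lemma}

\begin{proof}
The identity in \eqref{energy} and \eqref{coercive} give $\|\nabla v\|_2\le CE$. Since $\|b\|_X\le CE$, the first bound follows. Now apply the inequality in \eqref{energy} with $G=F_b-N(u,u)$. By \eqref{N2} we have $\|G\|_2\le CE+CE\|\tilde u\|_2\le CE+C\kappa\|u\|_X$. Therefore
\[
\|u\|_X^2\le CE^2+C\kappa E\|u\|_X,
\]
which implies the second bound.
\end{proof}

Since $\bar u\otimes\bar u$ is invariant under rotations, a pair that satisfies the differential equations in \eqref{NS} also satisfies \eqref{osc.eq} with
\begin{equation}\label{def.G}
G=F-N(u,u)=F-\tilde u\otimes u-\bar u\otimes\tilde u .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.main} {\rm(i)}]
We follow Leray \cite{L}. For $R<\infty$, the space $X_R$ is a Hilbert space with scalar product $\int\nabla v:\nabla\phi$, and it is compactly embedded in $L^4$. Define $\mathcal A:X_R\to X_R$ by
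\[
\int\nabla(\mathcal Av):\nabla\phi=-\int\big(F_b-(b+v)\otimes(b+v)\big):\nabla\phi-\alpha\int v\cdot\cD\phi,\qquad\phi\in X_R .
\]
This map is continuous with respect to the $L^4$ norm of $v$, hence continuous and compact on $X_R$. If $v=\lambda\mathcal Av$ with $0\le\lambda\le1$, then $\|\nabla v\|_2\le CE$ by \eqref{coercive} and $\int v\cdot\cD v=0$. The Leray-Schauder theorem gives a fixed point $v_R$, which is a weak solution of \eqref{eq.v} in $\Omega_R$.

By Lemma \ref{lem.apriori} and Poincar\'e's inequality, the fields $v_R$ are bounded in $X$ and in $W^{1,2}_{loc}(\R^2)$. Along a sequence $R\to\infty$ they converge weakly in $W^{1,2}_{loc}$ and strongly in $L^4_{loc}$. The limit $v$ lies in $X_\infty$ by lower semicontinuity, and it is a weak solution of \eqref{eq.v} in $\Omega$.

Put $u=b+v$. Then $h=f+\alpha\cD u-u\cdot\nabla u$ belongs to $L^{3/2}_{loc}(\overline\Omega)$, so $u$ is locally bounded by \eqref{stokes}. Consequently $h\in L^2_{loc}(\overline\Omega)$, and \eqref{stokes} gives $(u,\nabla p)\in W^{2,2}_{loc}(\overline\Omega)^2\times L^2_{loc}(\overline\Omega)^2$.

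It remains to check that $u\to0$ at infinity. For $\bar u$ this is Lemma \ref{lem.product}. For $\tilde u$ it is Lemma \ref{lem.pointwise}, which applies because $\tilde u\in W^{1,2}\subset L^4$ and because the tensor \eqref{def.G} is in $L^4$ by \eqref{N4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} {\rm(ii)}]
Let $(u,\nabla p)$ be any solution. Then $u$, $\bar u$, $\tilde u$, and the tensor \eqref{def.G} are bounded and tend to zero at infinity, so Lemma \ref{lem.pointwise} applies.

\emph{The oscillating part.} For $\delta>0$ set $\rho_\delta=(1+|x|)^{-2}+\delta$ and $A_\delta=\|\tilde u/\rho_\delta\|_\infty<\infty$. We have $k*\rho_\delta\le C_\alpha\rho_\delta$, with $C_\alpha$ independent of $\delta$. Indeed, the constant $\delta$ and the region $|y|\ge|x|/2$ are handled by $k\in L^1$, while
\[
\int_{|y|<|x|/2}\frac{k(x-y)}{(1+|y|)^2}\dd y\le Ck(x)\int_{|y|<|x|}\frac{\dd y}{|y|}\le C\min\{1,t_0|x|^{-2}\}.
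\]
Given $\eta>0$, we have $|u|+|\bar u|\le\eta$ outside some disk. Hence $|G|\le(K_\eta+\eta A_\delta)\rho_\delta$, with $K_\eta$ independent of $\delta$. Now \eqref{pointwise} with $G_2=0$ gives
\[
A_\delta\le K'_\eta+CC_\alpha\eta A_\delta ,
\]
with $K'_\eta$ independent of $\delta$. Fix $\eta$ so that $CC_\alpha\eta\le\frac12$, and let $\delta\to0$. We obtain
\begin{equation}\label{osc.decay}
\tilde u\in L^\infty_2(\R^2)^2 .
\end{equation}

\emph{The mean.} Write $\bar u=a(r)e_\theta$, and set
\[
M=\int_{\partial\Omega}y^\bot\cdot\big(T(u,p)\nu\big)\dd\sigma_y,\qquad\mu(r)=\int_{\Omega_r}y^\bot\cdot f\dd y .
\]
The equation reads $\dv(T(u,p)-u\otimes u)+\alpha\cD u+f=0$. The tensor here is symmetric, and $x^\bot\cdot\cD u=\dv((x^\bot\cdot u)x^\bot)$. Multiplying by $x^\bot$, we get
\[
\dv\Big(T(u,p)x^\bot-(x^\bot\cdot u)(u-\alpha x^\bot)\Big)+x^\bot\cdot f=0 .
\]
Integrate this over $\Omega_r$ for $r>R_0$. On $\partial\Omega$ we have $u-\alpha x^\bot=0$. On $|x|=r$ we have $e_\theta\cdot Te_r=r\partial_r(u_\theta/r)+r^{-1}\partial_\theta u_r$ and $u_r=\tilde u_r$. The result is
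\begin{equation}\label{ode}
2\pi r^3\Big(\frac ar\Big)'=-M-\mu(r)+r^2\int_0^{2\pi}\tilde u_r\tilde u_\theta\dd\theta .
\end{equation}
Next, $x^\bot\cdot f=\dv(F^\top x^\bot)+F_{12}-F_{21}$. Testing this identity with radial functions shows that, for some constant $\mu_\infty$ and a.e.\ $r>R_0$,
\begin{equation}\label{mu}
\mu(r)=\mu_\infty-\int_{|x|>r}(F_{12}-F_{21})\dd x+\int_{|x|=r}x^\bot\cdot Fe_r\dd\sigma .
\end{equation}
Put $\beta=M+\mu_\infty$. Insert \eqref{mu} into \eqref{ode}, divide by $2\pi r^3$, and integrate from $r$ to $\infty$, where $a/r$ vanishes. This gives
\begin{equation}\label{mean.decay}
r\Big|a(r)-\frac\beta{4\pi r}\Big|\le\esssup_{|x|\ge r}|x|^2\big(|F|+|\tilde u|^2\big)+\int_{|x|\ge r}|F_{12}-F_{21}|\dd x,\qquad r>R_0 .
\end{equation}
By \eqref{osc.decay} the right-hand side is bounded, so $u\in L^\infty_1(\Omega)^2$.

If $F\in L^\infty_{2,0}$, the right-hand side of \eqref{mean.decay} tends to zero, and \eqref{asymp} follows. In this case $\mu(r)\to\mu_\infty$ by \eqref{mu}. Fubini's theorem then gives
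\[
\int_\Omega e^{-\delta|y|^2}y^\bot\cdot f\dd y=\int_0^\infty2\delta re^{-\delta r^2}\mu(r)\dd r\to\mu_\infty\qquad\text{as }\delta\downarrow0,
\]
which is \eqref{beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} {\rm(iii)}]
Take $\epsilon_0\le1$. Then $\kappa<1$ and $|\alpha|<1$, so $C$ depends only on $\Omega$. Let $u^1,u^2$ be solutions with finite Dirichlet integral. By (ii) and \eqref{osc.decay}, the fields $u^j-b$ lie in $X_\infty\cap L^4$. They are weak solutions of \eqref{eq.v}, so $\|u^j\|_X\le CE$ by Lemma \ref{lem.apriori}.

The difference $w=u^1-u^2\in X_\infty$ satisfies \eqref{weak} with $G=-N(u^1,w)-N(w,u^2)$. By \eqref{energy} and \eqref{N2},
\[
\|w\|_X\le C\|G\|_2\le C|\alpha|^{-\frac12}\big(\|u^1\|_X+\|u^2\|_X\big)\|w\|_X\le C\kappa\|w\|_X .
\]
If $C\epsilon_0<1$, then $\nabla w=0$, and $w=0$ because it vanishes on $\Omega^c$. The equation then determines $\nabla p$.
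\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

The uniqueness class in \cite[Theorem 1.1]{HMN} is described by the bounds of \cite[Theorem 4.1]{HMN} with $\gamma=0$. They play no role above, but we verify them to complete the comparison. Set
\[
L=\big|\log|\alpha|\big|,\qquad E_1=E+\|f\|_{L^2(\Omega_{6R_0})}.
\]
Multiplying \eqref{mu} by $-\varphi'(r)$ and integrating in $r$, we find
\[
\mu_\infty=\int_\Omega\big\{\varphi\,y^\bot\cdot f+(1-\varphi)(F_{12}-F_{21})+y^\bot\cdot F\nabla\varphi\big\}\dd y .
\]
This is the number denoted by $b_\Omega[f]$ in \cite{HMN}.

\begin{lemmaA}
Assume $0<|\alpha|<e^{-1}$ and \eqref{small.HMN} with $\epsilon=\epsilon(\Omega)$ small. Write the solution of Theorem \ref{thm.main} {\rm(iii)} as
\[
u=\alpha\varphi x^\bot+\beta(1-\varphi)\frac{x^\bot}{4\pi|x|^2}+w,\qquad\beta=M+\mu_\infty .
\]
Then $\|\nabla u\|_{L^2(\Omega)}\le(\|F\|_2+C|\alpha|)/\sqrt{1-|\alpha|}$, and
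\begin{equation}\label{class}
\|w\|_{L^\infty_1(\Omega)}\le C\Big(|\alpha|^{-\frac12}\big(E_1+|\mu_\infty|\big)+L\|F\|_{L^\infty_2}+\|F_{12}-F_{21}\|_1\Big).
\end{equation}
\end{lemmaA}

\begin{proof}
The first bound follows from \eqref{energy}, \eqref{coercive}, and $1-|\alpha|/2\ge\sqrt{1-|\alpha|}$.

By \eqref{small.HMN} we have $L(E_1+\|F\|_{L^\infty_2})\le C\epsilon|\alpha|^{1/2}$. Apply \eqref{stokes} with $q=\frac32$ on $\Omega_{5R_0}\subset\Omega_{6R_0}$, and then with $q=2$ on $\Omega_{2R_0}\subset\Omega_{5R_0}$. Together with \eqref{apriori} and \eqref{N2}, this gives
\[
\|u\|_{L^\infty(B_{5R_0})}+\Lambda+|M|\le CE_1 ,
\]
where $\Lambda$ is formed with the tensor \eqref{def.G}. For $|x|\ge4R_0$ we have $\log(1+t_0|x|^{-2})\le C\min\{L,|\alpha|^{-1/2}|x|^{-1}\}$, and splitting the integrals at $|y|=|x|/2$ shows that
\[
k*(1+|\cdot|)^{-2}\le CL|x|^{-1},\qquad k*(1+|\cdot|)^{-1}\le C|\alpha|^{-\frac12}|x|^{-1}.
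\]

We use \eqref{pointwise} twice. First take $G_1=F$ and $G_2=-N(u,u)$. By \eqref{N4} and \eqref{apriori} we have $t_0^{1/4}\|G_2\|_4\le C\kappa E\le CE$. With \eqref{mean}, this gives
\[
\|u\|_\infty+\|\bar u\|_\infty\le CL\big(E_1+\|F\|_{L^\infty_2}\big)\le C\epsilon|\alpha|^{\frac12}.
\]
Next let $A=\|\tilde u\|_{L^\infty_1}$, which is finite by \eqref{osc.decay}. Take $G_2=0$ and
\[
\rho=\|F\|_{L^\infty_2}(1+|x|)^{-2}+C\epsilon|\alpha|^{\frac12}A(1+|x|)^{-1}.
\]
We obtain $A\le C(|\alpha|^{-1/2}E_1+L\|F\|_{L^\infty_2})+C\epsilon A$. For small $\epsilon$ the last term is absorbed, and then $A\le1$.

For $|x|\ge2R_0$ we have $w=\tilde u+(a-\beta/(4\pi r))e_\theta$, so \eqref{mean.decay} gives
\[
|x||w|\le A+A^2+\|F\|_{L^\infty_2}+\|F_{12}-F_{21}\|_1 .
\]
For $|x|\le2R_0$ we have $|w|\le C(E_1+|\mu_\infty|)$. These two bounds prove \eqref{class}.
\end{proof}

\end{document}
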